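# Shortest pivot sequences and diameters of simple polytopes are inapproximable

Claude

*Autonomous unpublished manuscript*

## Abstract

For nondegenerate linear programs with $n$ constraints, we prove that it is NP-hard to decide whether the optimum can be reached in $n^{\varepsilon}$ simplex pivots or requires $n/3$. For simple polytopes, we prove that it is $\Pi_2^p$-hard to decide whether the diameter is at most $n^{\varepsilon}$ or at least $n^{1-\varepsilon}$. Both results hold with all constraint data in $\{0,\pm1\}$. The previous hardness factors were $(1-\varepsilon)\ln n$ and a constant slightly above $1$, and both used degenerate polytopes. Under a standard subexponential hardness assumption, we also show that the diameter can be approximated within some polynomial in $n$ if and only if the polynomial Hirsch conjecture holds.

## 1. Introduction

Call a system $Ax\le b$ with $n$ rows in $\mathbb R^d$ **simple** if its solution set $P$ is nonempty and bounded, and at most $d$ rows are tight at any point of $P$. This is the nondegeneracy assumption of the simplex method. A path in the graph of $P$ is **monotone** if a given linear objective strictly increases along it. The **pivot distance** of a vertex is the length of a shortest monotone path from it to an optimal vertex.

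We study two questions. Can an efficient pivot rule come close to the pivot distance? Can the diameter of a simple polytope be estimated efficiently? The exact versions were posed by De Loera, Kafer and Sanità [DKS] and by Kaibel and Pfetsch [KP, Problem 10].

### Previous results

**Pivot distance.** For degenerate polytopes, hardness of approximating shortest monotone paths was first shown in [DKS]. Cardinal and Steiner [CS] ruled out every constant factor. The best bound I know is $(1-\varepsilon)\ln n$, due to Cardinal, Mann, Suzuki, Suzuki, Tamura and Zhou [C+].

For simple polytopes, Black and Steiner [BS] proved that exact computation is NP-hard, by a reduction from Partition. Dorfer [Do] proved NP-hardness of the non-monotone distance on associahedra. Polynomial hardness factors are known for circuit walks [BNS], but those walks need not follow edges.

**Diameter.** Frieze and Teng [FT] proved weak NP-hardness, and Sanità [Sa] proved strong NP-hardness and an APX-hardness result. Nöbel and Steiner [NS] proved NP-hardness for bipartite perfect matching polytopes. For those polytopes, Wulf [Wu] proved $\Pi_2^p$-hardness of exact computation and NP-hardness of approximation within some constant greater than $1$.

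All these polytopes are degenerate. For simple polytopes, the best result I know is NP-hardness of exact computation [BS].

### New results

Fix $0<\varepsilon<1/2$. Theorems A and B concern simple systems with $n$ rows, at most $n^\varepsilon$ variables, and all entries of $A$ and $b$ in $\{0,\pm1\}$.

**Theorem A.** Given such a system, a start vertex, and an integer objective $c$ with $\|c\|_\infty\le n$ and a unique optimum, it is NP-hard to distinguish the following cases.

- The pivot distance is at most $n^\varepsilon$.
- Every path from the start to the optimum, monotone or not, has length at least $n/3$.

**Theorem B.** Given such a system, it is $\Pi_2^p$-hard to distinguish $\operatorname{diam}P\le n^\varepsilon$ from $\operatorname{diam}P\ge n^{1-\varepsilon}$.

Since $\varepsilon$ is arbitrary, distance, pivot distance and diameter are all strongly NP-hard to approximate within $n^{1-\varepsilon}$ on simple polytopes. Unless $\mathrm P=\mathrm{NP}$, no polynomial-time pivot rule always stays within that factor of the pivot distance.

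It also follows that deciding $\operatorname{diam}P\le k$, with $k$ in unary, is $\Pi_2^p$-complete for simple polytopes. For membership, quantify over pairs of bases and then over paths.

A superlinear gap requires polytopes of superlinear diameter. The next theorem turns any polytope of large diameter into a gap. An instance of **Subset Sum** consists of $w\in\mathbb Z_{>0}^m$ and $T\in\mathbb Z_{>0}$. It is solvable if $w\cdot x=T$ for some $x\in\{0,1\}^m$.

**Theorem C.** Let $R$ be a simple rational system with $N$ rows in dimension at least $2$, and let $u\ne v$ be vertices of $R$. From these and a Subset Sum instance with $m$ items, one can construct in polynomial time a simple system $P$ with $n\le5mN^2$ rows, a start vertex, and an objective with a unique optimum, such that:

- If the instance is solvable, then $\operatorname{diam}P\le4n$ and the pivot distance is at most $n$.
- Otherwise, every path from the start to the optimum has length at least $\operatorname{dist}_R(u,v)$.

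Let $H(N)$ be the largest diameter of a real polytope with at most $N$ facets. The polynomial Hirsch conjecture states that $H(N)\le N^{O(1)}$.

A language is in SUBEXP if, for every $\delta>0$, it can be decided in time $2^{O(\ell^\delta)}$ on inputs of length $\ell$. For io-SUBEXP, the algorithms need only be correct for infinitely many input lengths.

**Theorem D.** Suppose that the polynomial Hirsch conjecture is false and that $\mathrm{NP}\not\subseteq\text{io-SUBEXP}$. Then for no constant $C\ge1$ can a polynomial-time algorithm distinguish the following cases for simple rational systems with $n$ rows.

- The diameter is at most $4n$ and the pivot distance is at most $n$.
- Every path from the start to the optimum has length greater than $n^C$.

If $\log H(N)/\log N\to\infty$, the assumption $\mathrm{NP}\not\subseteq\mathrm{SUBEXP}$ suffices.

If the conjecture holds, the constant output $1$ approximates the diameter within $n^{O(1)}$. So, assuming $\mathrm{NP}\not\subseteq\text{io-SUBEXP}$, a polynomial-time $n^{O(1)}$-approximation exists exactly when the conjecture holds.

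OpenAI has recently announced a disproof of the conjecture, which I know only through the account in [CW]. Given that disproof and the complexity assumption, no efficient pivot rule guarantees $n^{O(1)}$ pivots even on programs where $n$ pivots suffice. Theorem D needs no information about the coefficients of the counterexamples. Theorems A–C are unconditional.

### The idea

We use the tower method of Nöbel and Steiner [NS]. They attach long, simple gadgets whose height is a free parameter much larger than the instance. A distant pair of vertices is placed inside these towers, and a certificate for the instance speeds up their traversal. For the upper bound, an arbitrary vertex is first moved to a normal form.

In [NS], the certificate saves only a small fraction of the height. Our towers are polygons, and the certificate opens a chord that skips the whole height. Theorem C then replaces the polygon by an arbitrary simple polytope.

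Storing universal variables in the states of such gadgets is an idea of Wulf [Wu]. Cubes cut by knapsack inequalities appear in [FT, BS], and Lemma 2 below is a form of the deformed product [AZ]. Our results do not address matching polytopes or circuit diameters.

## 2. Preliminaries

In a simple system, the rows tight at any feasible point are linearly independent, since they are all tight at some vertex. Vertices correspond to feasible bases, and two vertices are adjacent exactly when their bases differ in one row. To **release** a row at a vertex is to follow the edge on which the other $d-1$ tight rows stay tight. Products of simple systems are simple.

**Lemma 1.** Add to a simple system one inequality whose hyperplane contains no vertex. If the result is feasible, it is simple.

*Proof.* A point with $d+1$ tight rows would have $d$ tight old rows. It would therefore be an old vertex on the new hyperplane. ∎

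**Lemma 2.** Let $K$ be given by a simple system and let $b(p)$ be affine in $p$. Suppose the fibre $Ax\le b(p)$ is simple for every $p\in K$. Then all fibres have the same feasible bases. Moreover, the system
$$p\in K,\qquad Ax\le b(p)$$
is simple, and its graph is the Cartesian product of the graph of $K$ and the graph of a fibre.

*Proof.* The set of $p\in K$ for which a given basis is feasible is closed. It is also open in $K$, because all rows outside a feasible basis have positive slack. As $K$ is connected, the feasible bases do not depend on $p$.

Basic solutions are affine in $p$, so the combined system is bounded. At most $\dim K+\dim x$ rows are tight at any feasible point. Equality holds exactly when $p$ is a vertex of $K$ and $x$ is a vertex of its fibre. Hence the feasible bases are the unions of one feasible basis of each system. ∎

**Lemma 3.** Let $Ax\le b$ be an integer system in $\mathbb R^d$. Let $D\ge1$ bound the absolute values of all minors of $A$, and put
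$$\gamma=\frac1{5d^2D^3}.$$
For a basis $B$, let $\sigma_j(B,e)$ be the slack of row $j$ of $Ax\le b+e$ at the basic solution of $B$. If $\|e\|_\infty\le\gamma$, each of the following quantities has the same sign as at $e=0$, provided it is nonzero there:

1. $\sigma_j(B,e)$;
2. $\sum_{j\in S}\big(\sigma_j(B,e)-\sigma_j(B',e)\big)$, for bases $B,B'$ and $|S|\le d$.

In particular, if $Ax\le b$ is simple, then $Ax\le b+e$ is simple with the same feasible bases.

*Proof.* By Cramer's rule, nonzero values at $e=0$ have absolute value at least $1/D$ in (1) and at least $1/D^2$ in (2). Each slack changes by
$$|e_j-a_jA_B^{-1}e_B|\le(1+dD)\gamma\le\frac{2}{5dD^2}.$$
This proves both sign claims. For a simple system, infeasible bases therefore stay infeasible, and feasible bases keep all their other slacks positive. The recession cone is unchanged. ∎

## 3. One polygon: pivot distance

**Proposition 4.** Given a Subset Sum instance and an integer $h\ge2$, there is an explicit simple integer system with $m+3$ variables and $2h+2m+3$ rows, with start and target vertices. Its objective is the sum of the rows tight at the target. If the instance is solvable, the pivot distance is at most $m+4$. Otherwise, the start and target are at distance at least $h$.

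*Proof.* Let
$$Q=\operatorname{conv}\{(t,t^2):t\text{ odd},\ 3-2h\le t\le2h+1\}$$
in the $(t,y)$-plane. This is a $2h$-gon. Its vertices $p_0=(2h+1,(2h+1)^2)$ and $p_1=(1,1)$ are at distance $h$. Its top edge lies on $y=4t+y_0$, where $y_0=(2h-3)(2h+1)>1$.

Put $W=\sum_iw_i$ and $G=2h+2$. Define $P$ by
$$(t,y)\in Q,\qquad(x,s)\in[0,1]^m\times[0,1],\qquad G\,(w\cdot x-Ws-T)\le t.$$
Call the last row the **cut**. At a vertex of $Q\times[0,1]^{m+1}$, its left side is even and its right side is odd. So $P$ is simple by Lemma 1. Since $|t|<G$ on $Q$, the cut is slack whenever $x=0$ or $s=1$.

The start is $(p_0,\mathbf0,0)$ and the target is $(p_1,\mathbf1,1)$. The rows of $Q$ tight at $p_1$ are $-y\le-1$ and $4t-y\le3$. So the objective is
$$4t-2y+\textstyle\sum_ix_i+s,$$
and the target is its unique maximizer.

*Suppose $w\cdot x^*=T$ with $x^*\in\{0,1\}^m$.* Raise the coordinates in the support of $x^*$ one at a time. The cut stays slack, since $t>0$.

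The face $x=x^*$, $s=0$ of $P$ is the polygon $Q\cap\{t\ge0\}$. In it, follow the three edges
$$p_0\to(0,y_0)\to(0,1)\to p_1.$$
They increase the objective by $4(2h+1)$, $2(y_0-1)$ and $4$. Finally raise $s$, and then the remaining coordinates of $x$. This monotone path has $m+4$ edges.

*Suppose the instance is unsolvable.* The fibre over $(t,y)\in Q$ is the cube cut by $w\cdot x-Ws\le T+t/G$. Since $|t/G|<1$, a cube vertex on this hyperplane would satisfy $w\cdot x-Ws=T$. That is impossible for $s=0$ by assumption, and for $s=1$ because $T>0$.

By Lemmas 1 and 2, the graph of $P$ is a Cartesian product with the graph of $Q$ as a factor. So the start and target are at distance at least $h$. ∎

## 4. Many polygons: diameter

The following problem is $\Pi_2^p$-complete [BKLPR]. Given integer vectors $u\in\mathbb Z^k$ and $w\in\mathbb Z^m$ and an integer $T$, decide whether
$$\forall a\in\{0,1\}^k\ \ \exists x\in\{0,1\}^m:\quad u\cdot a+w\cdot x=T.\tag{1}$$

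We may assume all weights are positive, by complementing variables of negative weight and deleting those of weight zero. We may assume $k\ge1$: add one universal and one existential variable of the same very large weight, and add that weight to $T$. We may also assume $T\ge\sum_i u_i$, since otherwise (1) fails for $a=\mathbf1$.

Fix an integer $h\ge1$. Let $G=2^q$ be the least power of two exceeding $2hk+1$, and put $\mu=m+q$. With $I=\{0,\dots,2h\}$, define the towers
$$Q_i=\operatorname{conv}\{(t,t^2):t\in I\cup(Gu_i+I)\},\qquad i=1,\dots,k.$$
The edge of $Q_i$ from $(0,0)$ to the rightmost vertex is its **lid**. The other edges form its **chain**. The two clusters of vertices represent $a_i=0$ and $a_i=1$.

Let $P$ consist of all points with $p_i=(t_i,y_i)\in Q_i$ and $\xi=(x,z)\in[0,1]^m\times[0,1]^q$ that satisfy the cut
$$\tau:=\sum_{i=1}^kt_i+G\,w\cdot x+\sum_{l=0}^{q-1}2^lz_l\ \le\ \beta+\tfrac12,\qquad\beta:=GT+2hk.$$
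This system has $2k+\mu$ variables and $k(4h+2)+2\mu+1$ rows. The cut is slack whenever $\xi=0$. The function $\tau$ is integral at the vertices of the product $\prod_iQ_i\times[0,1]^\mu$, so $P$ is simple by Lemma 1.

**Proposition 5.** If (1) holds, then $\operatorname{diam}P\le2(k+1)(2\mu+3)$. Otherwise, $\operatorname{diam}P\ge h$.

*Proof. Suppose (1) holds.* We walk from an arbitrary vertex to the origin. A vertex on the cut lies inside an edge of the product, and it is adjacent to the feasible endpoint of that edge. So in at most one step we reach a vertex of the product. In at most $\mu$ more steps, lower $\xi$ to $0$.

Now move each $p_i\neq(0,0)$ in turn to $(0,0)$, leaving the other towers fixed. If $p_i$ is the rightmost vertex, follow the lid.

Otherwise, write $t_j=Gu_ja_j+r_j$ for every $j$, with $a_j\in\{0,1\}$ and $r_j\in I$. Choose $x$ for this $a$ as in (1). Let $z$ be the binary expansion of $2hk-\sum_jr_j\in[0,2hk]$. Raise the coordinates of $\xi$ one at a time until $\xi=(x,z)$. Along the way $\tau$ increases to exactly $\beta$, so these steps are feasible.

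The face of $P$ obtained by fixing everything except $p_i$ is now the polygon $Q_i\cap\{t\le t_i+\frac12\}$. Follow the chain to the line $t=t_i+\frac12$, follow that line to the lid, and follow the lid to $(0,0)$. This takes three steps. Then lower $\xi$ to $0$ again.

Thus every vertex is within $1+\mu+k(2\mu+3)\le(k+1)(2\mu+3)$ steps of the origin.

*Suppose (1) fails for $a$.* Call a point **confined** if $r_i:=t_i-Gu_ia_i\in[0,2h]$ for all $i$. At a confined point with integral $\xi$,
$$\tau-\beta-\tfrac12=G\,(u\cdot a+w\cdot x-T)+\Big(\sum_ir_i+\sum_l2^lz_l-2hk-\tfrac12\Big).$$
The first term is a nonzero multiple of $G$. The second lies in $[-2hk-\frac12,\ G-\frac32]$, so its absolute value is less than $G$. Hence the cut is not tight at such a point.

We claim that along an edge of $P$ with a confined endpoint, each $p_i$ stays within one edge of $Q_i$. Exactly $2k+\mu-1$ rows are tight along the whole edge. Suppose none of them belongs to $Q_i$. The other polygons supply at most $2k-2$ of them, the cube at most $\mu$, and the cut at most one. All three bounds must then be attained. So $\xi$ is integral and the cut is tight at the confined endpoint, a contradiction.

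Start at the vertex with $\xi=0$ and all $r_i=h$. We show that after $j\le h$ steps of any walk, each $p_i$ is on its chain and $|r_i-h|\le j$. If this holds for some $j<h$, the current vertex is confined. Every edge of $Q_i$ containing $p_i$ is then a chain edge on which $|r_i-h|\le j+1$, so the claim gives the statement for $j+1$.

In particular, $t_1>0$ after fewer than $h$ steps. So the origin is at distance at least $h$. ∎

## 5. Coefficients in $\{0,\pm1\}$

The next lemma removes large coefficients. The number of variables it adds does not depend on the number of rows.

**Lemma 6.** Let $P$ be a simple integer system with $n$ rows in $\mathbb R^d$, with entries of absolute value less than $2^L$. In polynomial time one can construct a simple system $P'$ with all entries in $\{0,\pm1\}$ and the following properties, where $M=O(d(L+\log d))$.

1. $P'$ has $d+M$ variables and between $n$ and $n+2M$ rows.
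2. The graph of $P'$ is the Cartesian product of the graph of $P$ and the graph of a polytope $\Sigma$ with $\operatorname{diam}\Sigma\le M$.
3. Let $v$ and $o$ be vertices of $P$ and $\Sigma$. Let $c$ be the sum of the rows of $P$ tight at $v$, and let $c'$ be the sum of the rows of $P'$ tight at $(v,o)$. Then every $c$-monotone path in $P$ is $c'$-monotone in the copy of $P$ over $o$.

*Proof.* Take $\gamma$ from Lemma 3 with $D=d!\,2^{dL}$. Let $r$ be least with $(d+1)2^{L-r}\le\gamma$. Then $r=O(d(L+\log d))$. We use three groups of rows.

*A small positive number.* Put $\delta_0=1$. For $i=1,\dots,r$, introduce variables $\delta_i,\alpha_i,\beta_i,\theta_i$ and the five rows
$$\alpha_i\le\delta_i,\quad\beta_i\le\delta_i,\quad\delta_{i-1}\le\delta_i+\alpha_i+\beta_i,\quad\delta_i\le\theta_i,\quad\delta_i+\theta_i\le\delta_{i-1}.$$
Their slacks satisfy
$$\sigma_1+\sigma_2+\sigma_3=3\delta_i-\delta_{i-1},\qquad\sigma_4+\sigma_5=\delta_{i-1}-2\delta_i.$$
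For fixed $\delta_{i-1}>0$, the slacks give an affine bijection from $\mathbb R^4$ onto the hyperplane
$$2(\sigma_1+\sigma_2+\sigma_3)+3(\sigma_4+\sigma_5)=\delta_{i-1}.$$
So the five rows define a $4$-simplex, on which $\delta_{i-1}/3\le\delta_i\le\delta_{i-1}/2$. Hence $0<\delta_r\le2^{-r}$ at every feasible point.

*Approximate powers of two.* Put $x_0=1$. For $0\le i\le d$ and $0\le l<L$, introduce a variable $z_{i,l}$ and the two rows
$$0\le\rho_{i,l}\le\delta_r,\qquad\text{where }\rho_{i,l}:=z_{i,l}-x_i-\sum_{l'<l}z_{i,l'}.$$
By induction on $l$, we have $z_{i,l}=2^lx_i+E_{i,l}$, where $E_{i,l}$ is linear in $\rho$ and $0\le E_{i,l}\le2^l\delta_r$.

*The original rows.* Write each row of $P$ as $\sum_{i=0}^da_ix_i\le0$. Expand each $|a_i|$ in binary and replace each term $2^lx_i$ by $z_{i,l}$.

All entries now lie in $\{0,\pm1\}$, and (1) holds with $M=4r+(d+1)L$.

Make the invertible affine change of variables from $(x,z)$ to $(x,\rho)$. The first two groups of rows then define a polytope $\Sigma$ that does not involve $x$. By repeated use of Lemma 2, $\Sigma$ is simple and its graph is a product of $r+(d+1)L$ complete graphs.

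The third group reads $Ax\le b+e(\rho)$, with $e$ linear and $\|e(\rho)\|_\infty\le(d+1)2^L\delta_r\le\gamma$ on $\Sigma$. Lemmas 3 and 2 show that $P'$ is simple and give (2).

On the face over $o$, the objective $c'$ equals a constant minus the sum of the slacks of the rows in the basis of $v$. So Lemma 3(2) gives (3). ∎

**Proof of Theorems A and B.** Let $\ell$ be an upper bound on the encoding length of the instance, large in terms of $\varepsilon$. Put $h=\ell^{\lceil3/\varepsilon\rceil}$. Implied constants may depend on $\varepsilon$.

The systems of Sections 3 and 4 have $d,L=O(\ell)$, after doubling the cut in Section 4. Apply Lemma 6, with $M=O(\ell^2)$. The result has $n\ge h$ rows and $O(\ell^2)$ variables. Note that $n^\varepsilon\ge\ell^3$.

For Theorem A, fix a vertex $o$ of $\Sigma$. Use the start and target over $o$ and the objective $c'$. The target is the unique maximizer of $c'$, and $\|c'\|_\infty$ is at most the number of variables. If the instance is solvable, the pivot distance is at most $m+4\le n^\varepsilon$. Otherwise the distance is at least $h\ge n/3$, since $n=2h+O(\ell^2)$.

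For Theorem B, we have $n=O(\ell h)$. If (1) of Section 4 holds, the diameter is $O(\ell^2)\le n^\varepsilon$. Otherwise it is at least $h=\Omega(n/\ell)\ge n^{1-\varepsilon}$. ∎

## 6. Any polytope as a tower: proof of Theorem C

### The tower

Let $d=\dim R$. Use the slacks of the rows tight at $v$ as coordinates and rescale the other rows, so that $v=0$ and
$$R=\{z\in\mathbb R^d_{\ge0}:a_j\cdot z\le1\text{ for }j\in J\}.$$
Let $Y=\{y\in\mathbb R^d_{\ge0}:\sum_ly_l=1\}$, with coordinates $y_1,\dots,y_{d-1}$. Put $f(y)=\max_{j\in J}a_j\cdot y$. Since $R$ is bounded, $f>0$ on $Y$.

The map $z\mapsto(y,t)=(z,1)/\sum_lz_l$ is a bijection from $R\setminus\{v\}$ onto $\{(y,t):y\in Y,\ t\ge f(y)\}$. It preserves tight rows, because $y_l=tz_l$ and $t-a_j\cdot y=t(1-a_j\cdot z)$.

For an affine function $g$ with $g>f$ on $Y$, to be chosen later, put
$$K=\{(y,t):y\in Y,\ f(y)\le t\le g(y)\}.$$
Its rows are the **walls** $y_l\ge0$, the **floor rows** $t\ge a_j\cdot y$, and the **roof** $t\le g(y)$.

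Off the roof, at most $d$ rows are tight, as in $R$. On the roof, no floor row and at most $d-1$ walls are tight. So $K$ is simple. Its vertices are the images of the vertices of $R$ other than $v$, together with $d$ pairwise adjacent roof vertices.

Comparing bases shows that contracting the roof vertices to $v$ sends walks in $K$ to walks in $R$. Writing $u$ also for its image, we obtain
$$\operatorname{dist}_K(u,\text{roof})\ge\operatorname{dist}_R(u,v).\tag{2}$$

### Vertical hyperplanes

Let $\sigma_j$ be the slack functions of the walls and floor rows, all multiplied by one positive integer so that their coefficients are integers. For each floor row $j_0$ and each other wall or floor row $j$, define
$$\psi_{j,j_0}=\begin{cases}\sigma_j&\text{if $j$ is a wall},\\ \sigma_j-\sigma_{j_0}&\text{if $j$ is a floor row}.\end{cases}$$
These functions depend only on $y$. Number them $\psi_1,\dots,\psi_r$, where $d\le r\le N(N-1)$.

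Let $D$ bound the minors of the matrix of linear parts of all the $\sigma_j$ and $\psi_i$, and take $\gamma$ from Lemma 3. Put
$$\varphi_i=\eta\,(\gamma^i-\psi_i),$$
where the rational $\eta>0$ is chosen so that every $|\varphi_i|<1$ on $Y$. All these numbers can be taken of polynomial encoding length.

**Claim 1.** At any $p\in K$, the number of tight rows plus the number of vanishing $\varphi_i$ is at most $d$.

*Proof.* We first show that the vanishing $\sigma_j$, together with the $\psi_i$ for which $\varphi_i(p)=0$, have independent linear parts.

If not, take a minimal dependent subset. It contains some $\psi_i$, since $K$ is simple. By Cramer's rule, it has a combination $\sum\nu'_j\sigma_j+\sum\nu_i\psi_i$ that is constant, with nonzero integer coefficients of absolute value at most $D$. This constant is an integer. Evaluating at $p$ shows that it equals $\sum\nu_i\gamma^i$.

Since $D\gamma/(1-\gamma)<1$, this sum has absolute value less than $1$. For the same reason its lowest-order term dominates the rest, so it is nonzero. This is a contradiction.

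The claim follows off the roof. On the roof, all the functions just considered depend only on $y$, so there are at most $d-1$ of them. ∎

### Switches

Put $W=\sum_iw_i$. Define $P$ by $p\in K$ and, for $i=1,\dots,r$, a **switch**
$$(x^i,s^i)\in[0,1]^m\times[0,1],\qquad w\cdot x^i-Ws^i-T\le\varphi_i(p).$$
The last row is the cut of switch $i$. It is slack whenever $x^i=0$ or $s^i=1$. The number of rows is
$$n=N+1+r(2m+3)\le5mN^2.$$

A switch is **off** if $(x^i,s^i)=0$. It is **engaged** if $(x^i,s^i)$ is integral and its cut is tight. An engaged switch has $m+2$ tight rows and satisfies $\varphi_i(p)=0$, because $|\varphi_i|<1$. Any other switch has at most $m+1$ tight rows. By Claim 1, at most $d+r(m+1)$ rows are tight at any point, so $P$ is simple.

The face on which all switches are off is a copy of $K$. The start vertex is $u$ in this copy. The optimum will have $p$ on the roof.

**The unsolvable case.** For every $p\in K$, no cut passes through a vertex of its cube. By Lemmas 1 and 2, the graph of $P$ is a Cartesian product with the graph of $K$ as a factor. Then (2) gives the required lower bound.

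From now on, suppose that $w\cdot x^*=T$ with $x^*\in\{0,1\}^m$.

### The diameter

**Claim 2.** From any vertex of $P$, all switches can be turned off in at most $r(m+2)$ steps without releasing a row of $K$.

*Proof.* At a vertex, the count above holds with equality. So the number of tight rows of $K$ plus the number of engaged switches is $d$. The tight rows of $K$ and of the engaged switches are independent, and they are as many as the variables of $p$ and of those switches. They therefore fix these variables. Each other switch can thus move along the edges of its own fibre while everything else stays fixed.

Turn off each non-engaged switch by moving to a cube vertex, lowering $x^i$, and then lowering $s^i$. This takes at most $m+2$ steps per switch.

Next release the cut of an engaged switch. Only $p$ moves. Cuts of off switches are never tight, so the edge ends at a new row of $K$. The released switch is no longer engaged and can be turned off in at most $m+1$ steps. Repeat for each engaged switch. ∎

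**Claim 3.** From a non-roof vertex $p$ of $K$ with all switches off, the roof can be reached in at most $(d-1)m+d$ steps.

*Proof.* The basis $B$ of $p$ contains a floor row $j_0$, since at most $d-1$ walls can be tight. Let $S$ be the set of the $d-1$ switches $i(j)$ belonging to the pairs $(j,j_0)$ with $j\in B\setminus\{j_0\}$.

For $i\in S$ we have $\varphi_i(p)>0$, so we can raise $x^i$ to $x^*$ one coordinate at a time. Fixing all switch variables now gives the face
$$K\cap\{\varphi_i\ge0\text{ for }i\in S\}.$$
Its face $\sigma_{j_0}=0$ is exactly the box
$$\sigma_{j_0}=0,\qquad0\le\sigma_j\le\gamma^{i(j)}\quad(j\in B\setminus\{j_0\}).$$
Indeed, by Lemma 3(1), all other walls and floor rows are slack on this box. The roof is slack there because $g>f$.

Walk to the opposite corner of the box in $d-1$ steps. There all switches in $S$ are engaged. Release $j_0$. The $d-1$ independent equations $\varphi_i=0$ for $i\in S$ fix $y$, so this edge is vertical and ends on the roof. ∎

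Apply Claim 2, then Claim 3 if needed, then Claim 2 again. Every vertex is thus within $3r(m+2)$ steps of a roof vertex with all switches off. These vertices are pairwise adjacent, so
$$\operatorname{diam}P\le6r(m+2)+1\le4n.$$

### The monotone path

Let $B$ be the basis of $u$, and put $\alpha=\sum_{j\in B}\sigma_j$. Then $\alpha(y,t)=\alpha_0(y)+\kappa t$ with $\kappa>0$. The objective is $\alpha(p)$ plus the sum of all switch variables.

First follow the path of Claim 3 from $u$. Each step raises a switch variable, raises one $\sigma_j$ with $j\in B$ while fixing the others, or raises $t$ while fixing $y$. So this part is monotone.

Renumber so that $S=\{1,\dots,d-1\}$. For $i=1,\dots,d-1$, release the cut of switch $i$ and then raise $s^i$ to $1$. The second move is an edge, as in the proof of Claim 2, and it keeps that cut slack from then on. Each release moves along the roof until a new wall becomes tight. So we finish at a roof vertex of $K$.

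Let $e_i$ be the change in $y$ during the $i$-th release. These vectors can be computed from the walls and the $\varphi_i$, without knowing $g$ or $x^*$. Along $e_i$, the function $\varphi_i$ increases and $\varphi_{i+1},\dots,\varphi_{d-1}$ are constant. Hence the $e_i$ are linearly independent.

Choose an affine function $\lambda$ on $Y$ that increases along every $e_i$. By adding a small multiple of a suitable $y_l$, ensure that $\lambda$ has a unique maximizer on $Y$. Now set
$$g=(\lambda-\alpha_0)/\kappa+\Lambda,$$
with the constant $\Lambda$ large enough that $g>f$ on $Y$. All of this takes polynomial time.

On the roof, $\alpha=\lambda+\kappa\Lambda$. So every release increases the objective, and $\alpha$ has a unique maximizer $p^*$ on $K$, which is a roof vertex. Move to $p^*$ in at most one step. Then raise all remaining $s^i$, and finally all remaining coordinates of the $x^i$.

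We arrive at $(p^*,\mathbf1)$, the unique optimum. The path is monotone and has at most $r(m+1)+2d\le n$ edges. This proves Theorem C. ∎

## 7. Proof of Theorem D

The bounds on rows and path lengths in Theorem C do not depend on the coefficients of $R$. We can therefore afford to find $R$ by an exponential-time search.

We use two facts from real algebraic geometry [BPR, Chapter 13; BR]. Consider $s$ polynomials of degree at most $\Delta\ge2$ in $k$ variables, with integer coefficients of at most $\tau$ bits.

- **(R1)** The sign vectors they realize on $\mathbb R^k$ can be listed in time $\tau^{O(1)}(s\Delta)^{O(k)}$.
- **(R2)** If they are all nonnegative at some point, then they are all nonnegative at a point of norm at most $2^{\tau(s\Delta)^{O(k)}}$.

We also use the classical fact that, for a given dimension and number of facets, the maximum diameter is attained by a simple polytope [KW].

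**Lemma 7.** For $N\ge4$, one can compute in time $2^{N^{O(1)}}$ a simple rational system with at most $N$ rows and two of its vertices at distance $H(N)$.

*Proof.* For each $2\le d<n\le N$, treat the entries of the $n\times(d+1)$ matrix $(A\mid b)$ as $k\le N^2$ variables. Let $\mathcal F$ consist of the $d\times d$ minors of $A$ and the $(d+1)\times(d+1)$ minors of $(A\mid b)$. There are at most $2^{N+1}$ of these, each homogeneous of degree at most $N$.

If none of them vanishes, at most $d$ rows are tight at any point. By Cramer's rule, their signs determine the feasible bases and hence the graph. The signs also determine boundedness: a nonempty solution set is bounded exactly when every vertex has $d$ neighbours.

Simple polytopes keep their graphs under small perturbations of $(A\mid b)$. So for some $d$ and $n$, some sign vector without zeros describes simple systems of diameter $H(N)$.

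By (R1), list all realizable sign vectors $(\epsilon_F)_{F\in\mathcal F}$ without zeros. We find a rational realization of each as follows. By homogeneity, the inequalities $\epsilon_FF\ge1$ for $F\in\mathcal F$ have a common solution. By (R2), they have one in a cube $[-2^\beta,2^\beta]^k$ with $\beta=2^{N^{O(1)}}$.

On this cube, each $F$ has Lipschitz constant at most $\Gamma=N\cdot N!\cdot2^{\beta N}$ in the maximum norm. Repeatedly halve the box along a longest side, using (R1) to keep a half that contains a solution. After $2^{N^{O(1)}}$ halvings, every side is shorter than $1/\Gamma$. The centre of the box is then a rational point with the required signs.

For each resulting system, enumerate its at most $2^N$ bases and compute its graph. Among the nonempty bounded systems, return one of largest diameter, with a pair of vertices attaining it. ∎

**Proof of Theorem D.** Suppose a polynomial-time algorithm distinguishes the two cases for some $C$. Let $b\ge1$ be a constant such that Lemma 7 runs in time $2^{O(N^b)}$. Fix a language in NP and $0<\delta<1$.

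Given an input of length $\ell$, reduce it to a Subset Sum instance with $m\le\ell^a$ items, where $a$ is a constant. Put $N=\lfloor\ell^{\delta/b}\rfloor$. Compute $R,u,v$ by Lemma 7, apply Theorem C, and run the assumed algorithm. The total time is $2^{O(\ell^\delta)}$.

The system has $n\le5\ell^{a+2}$ rows. So the answer is correct on all inputs of length $\ell$ whenever
$$H(N)>(5\ell^{a+2})^C.$$
Since $\ell<(N+1)^{b/\delta}$, the right side is bounded by a fixed polynomial in $N$.

If the polynomial Hirsch conjecture is false, $H(N)$ exceeds that polynomial for infinitely many $N$. Every such $N$ arises from some $\ell$, so the algorithm is correct for infinitely many lengths. Thus $\mathrm{NP}\subseteq\text{io-SUBEXP}$.

If $\log H(N)/\log N\to\infty$, the algorithm is correct for all large $\ell$, and $\mathrm{NP}\subseteq\mathrm{SUBEXP}$. ∎
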